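\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}

\begin{document}

\title[Maximal averages in arbitrary codimensions]{Maximal averages over curves and manifolds of arbitrary codimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The maximal operator generated by the dilates of a nondegenerate curve in $\R^n$ has been conjectured to be bounded on $L^p$ exactly when $p>n$. This was known for $n\le4$. We prove it in all dimensions. More generally, we prove that the maximal operator of a manifold of type at most $k\ge2$, of any dimension and codimension, is bounded for $p>k$. The proof is a multiscale analysis, in one step of which the degenerate parameters are covered by neighborhoods of regular level sets. A new ingredient is a differential inequality for the entropy of a two-parameter family of boxes. No decoupling inequality is used.
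\end{abstract}

\maketitle

\section{Introduction}

\subsection{Backgrounds}

Maximal averages over thin sets have been studied since Stein's spherical maximal theorem \cite{Ste76}. Let $\ga$ be a smooth map from an open subset of $\R^d$ to $\R^n$. Let $\psi\ge0$ be a nonzero continuous function with compact support in that subset. Define
\begin{equation}
A_rf(x):=\int f(x-r\ga(s))\psi(s)\,ds,\qquad M_\ga f(x):=\sup_{r>0}|A_rf(x)|.
\end{equation}
One would like to know for which $p$ the operator $M_\ga$ is bounded on $L^p(\R^n)$.

Most of the literature concerns hypersurfaces. Bourgain \cite{Bou86} proved that the circular maximal operator is bounded for $p>2$, and Schlag \cite{Sch98} gave a geometric proof. For hypersurfaces with vanishing curvature, see \cite{SS85, IKM10, Oh25, BLMW26}.

At the other extreme are curves. A curve in $\R^n$ is \emph{nondegenerate} if $\ga'(s),\dots,\ga^{(n)}(s)$ are linearly independent for every $s$. The following conjecture is discussed in \cite{BGHS25, KLO23}.

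\begin{conjecture}\label{conj}
Let $n\ge2$. The maximal operator of a nondegenerate curve in $\R^n$ is bounded on $L^p(\R^n)$ if and only if $p>n$.
\end{conjecture}

For $n=2$ this is Bourgain's theorem. For $n=3$, Pramanik and Seeger \cite{PS07} proved boundedness for large $p$. The full range was obtained independently by Beltran, Guo, Hickman and Seeger \cite{BGHS25} and by Ko, Lee and Oh \cite{KLO22}. For $n\ge4$, Ko, Lee and Oh \cite{KLO23} reached $p>2n-2$. Gan, Maldague and Oh \cite{GMO25} improved this to $p>2n-4$, which settles $n=4$. To our knowledge, $p>2n-4$ is the best previous range for $n\ge5$.

These results on space curves are deduced from local smoothing estimates. Since the local smoothing estimate in \cite{GMO25} is sharp, that deduction cannot give Conjecture \ref{conj} for $n\ge5$. We work instead with a positive operator, and study it by a dichotomy of scales that resembles a broad-narrow analysis.

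The broad-narrow analysis is due to Bourgain and Guth \cite{BG11}. Gan, Guth and Oh \cite{GGO23} extended it to the restriction problem in arbitrary codimension by means of two ideas. First, caps are regarded as transverse when they do not cluster near the algebraic sets on which some subspace has a small projection to the tangent space. Second, these algebraic sets, which may be singular, are covered by neighborhoods of regular graphs at widely separated scales. The first idea resembles our non-concentration condition on the set of parameters $s$ that contribute to an average $A_rf(x)$. We use a simple version of the second in Lemma \ref{cover}(3).

\subsection{Main results}

\begin{definition}
The map $\ga$ has \emph{type at most $k$} on a set if, at every point $s$ of the set, the vectors $\p^\al\ga(s)$ with $1\le|\al|\le k$ span $\R^n$. It is \emph{$k$-complete} on the set if these vectors form a basis at every point.
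\end{definition}

\begin{theorem}\label{main}
Let $d,n\ge1$ and $k\ge2$. Suppose that $\ga$ has type at most $k$ on the support of $\psi$. Then $M_\ga$ is bounded on $L^p(\R^n)$ for every $p>k$.
\end{theorem}

Theorem \ref{main} follows from an incidence estimate. We write $|E|_\de$ for the number of cubes of the standard $\de$-grid that meet $E$.

\begin{theorem}[Incidence estimate]\label{incidence}
Let $k\ge1$, and let $\ga$ be $k$-complete on $[0,1]^d$. Let $0<\de<1$ and $\lambda>0$. Let $\cW\subset[0,1]^n\times[1,2]$ be a set of points $w=(x,r)$ whose $x$-coordinates are $\de$-separated. For each $w\in\cW$, let $Y(w)\subset[0,1]^d$ be a $\de$-separated set with $\#Y(w)\ge\lambda\de^{-d}$. Put
\[
E:=\{(s,x-r\ga(s)):w=(x,r)\in\cW,\ s\in Y(w)\}.
\]
Then for every $\e>0$,
\begin{equation}\label{incidenceineq}
|E|_\de\ge c_{\e,\ga}\,\de^\e\lambda^{k+1}\de^{-d}\,\#\cW.
\end{equation}
\end{theorem}

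For curves and $\lambda\sim1$, this is a discretized restricted projection theorem of the kind proved by decoupling in \cite{GGW24}. What we need, and what is new, is the exponent $k+1$.

Let us outline the proof. We group the pairs $(w,s)$ into boxes in which $r$ is known up to $\de^a$ and $s$ is known up to $\de^b$. Inside such a box, the radii have a local dimension $q(a,b)$. The sets $Y(w)$ have a local codimension $\omega(b)$ at scale $\de^b$. We call the pair of scales $(a,b)$ \emph{broad} if $q(a,b)>\omega(b)$, and \emph{narrow} otherwise.

At a broad pair, the parameters cannot cluster near an algebraic hypersurface, and an $L^2$ argument shows that the centers $x$ fill the box. At a narrow pair there are few radii, and a counting bound suffices. The two cases combine into one first order differential inequality in $(a,b)$, which we integrate.

Having two scale parameters is essential. At almost every $(a,b)$, it makes the new digits of $r$ and of $s$ nearly independent of the other data. This is modeled on the product structure of conditional measures in the work of Einsiedler and Katok \cite{EK03}. Averaging entropy over scales goes back to \cite{HS12}, and a related multiscale argument for lines in $\R^3$ appears in \cite{KWZ23}. The $L^2$ argument is a variant of those in \cite{Fal82, GSW19}.

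\subsection{Examples}

\subsubsection{Curves}
A nondegenerate curve in $\R^n$ is $n$-complete. Theorem \ref{main} and Subsection \ref{necessary} give the following.

\begin{corollary}
Conjecture \ref{conj} is true for every $n\ge2$.
\end{corollary}

\subsubsection{Maximal codimension}
The Parsell--Vinogradov manifold $\ga(s)=(s^\al)_{1\le|\al|\le k}$ is $k$-complete.

\begin{corollary}
Let $d\ge1$ and $k\ge2$. The maximal operator of the Parsell--Vinogradov manifold of degree $k$ in $d$ variables is bounded on $L^p$ if and only if $p>k$.
\end{corollary}

Thus the range in Theorem \ref{main} is the best one that depends only on $d$ and $k$. A particular manifold, such as a sphere, may admit a larger range.

\subsection{Necessary condition}\label{necessary}

We recall the standard example. Suppose that $\psi(s_0)>0$, and that $\xi\in\R^n$ satisfies
\begin{equation}\label{contact}
\xi\cdot\ga(s_0)\ne0,\qquad |\xi\cdot(\ga(s)-\ga(s_0))|\lesssim|(s-s_0)_1|^k\quad\text{near }s_0,
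\end{equation}
where $(s-s_0)_1$ is the first coordinate. On a large ball, let $f(y)=|\xi\cdot y|^{-1/k}|\log|\xi\cdot y||^{-1}$ when $|\xi\cdot y|$ is small, and let $f=0$ elsewhere. Then $f\in L^p$ for $p\le k$. For $x$ near $\ga(s_0)$, take $r=\xi\cdot x/\xi\cdot\ga(s_0)$. By \eqref{contact}, $A_rf(x)=\infty$. So $M_\ga$ is unbounded for $p\le k$.

For the Parsell--Vinogradov manifold, choose $s_0$ with first coordinate $c\ne0$, and choose $\xi$ with $\xi\cdot\ga(s)=(s_1-c)^k-(-c)^k$.

For a nondegenerate curve, let $\xi(s)$ be a smooth unit normal to $\ga'(s),\dots,\ga^{(n-1)}(s)$. Suppose that $\xi\cdot\ga$ vanishes on an interval. Differentiating gives $\xi^{(i)}\cdot\ga^{(j)}=0$ for $i+j<n$, and $\xi^{(i)}\cdot\ga^{(n-i)}=\pm\xi\cdot\ga^{(n)}\ne0$. Then the matrix $(\xi^{(i)}\cdot\ga^{(j)})_{0\le i,j\le n}$ has rank $n+1$, which is impossible in $\R^n$. Hence \eqref{contact} holds with $k=n$ for a dense set of $s_0$.

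\subsection{Notations}

We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, where $C$ may depend on $\ga$, $\psi$ and the fixed exponents, but not on the scales. Put $e(t):=e^{2\pi it}$. The symbol $\E$ denotes the average over a finite set. Cubes of side $t$ that are being counted belong to the standard $t$-grid.

\section{Broad estimates}

In this section we prove the estimate that will be applied at broad pairs of scales. Fix $1\le j\le k$, and put
\[
\nu(\sigma):=(\sigma^\al/\al!)_{1\le|\al|\le j}\in\R^N,\qquad\sigma\in\R^d.
\]

\begin{definition}
Let $0\le\omega<q\le1$ and $\eta>0$. Let $U\subset[-2,2]$ and $\Sigma\subset[-2,2]^d$ be nonempty and $\De$-separated. We call $(U,\Sigma)$ \emph{$(q,\omega,\eta)$-broad} if
\begin{equation}\label{frostman}
\#(U\cap I)\le\De^{-\eta}t^q\,\#U,\qquad\#(\Sigma\cap J)\le\De^{-\eta}t^{d-\omega}\,\#\Sigma
\end{equation}
for all $\De\le t\le1$, all intervals $I$ of length $t$, and all cubes $J$ of side $t$.
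\end{definition}

\begin{theorem}\label{broad}
Let $0\le\omega<q\le1$. There is $C=C(d,k,q,\omega)$ such that the following holds for all $A\ge1$ and $\eta>0$, once $\De$ is sufficiently small.

Let $(U,\Sigma)$ be $(q,\omega,\eta)$-broad. For $u\in U$, let $V_u\subset\R^N$ be $\De$-separated with $1\le\#V_u\le M$. Suppose that there are at least $\De^\eta\,\#\Sigma\,(\#U)^2M$ tuples $(\sigma,u,v,u',v')$ with $\sigma\in\Sigma$, $v\in V_u$, $v'\in V_{u'}$ and
\begin{equation}\label{relation}
|v'-v-(u'-u)\nu(\sigma)|\le A\De.
\end{equation}
Then $M\ge\De^{-N+C\eta}$.
\end{theorem}

We will use the oscillation of $e(u\,\xi\cdot\nu(\sigma))$. It degenerates where $\nabla(\xi\cdot\nu)=0$, that is, where the line $\R\xi$ projects to zero in the tangent space of $\nu$. This is one of the sets in \cite[Definition 1.1]{GGO23}. The next lemma covers a neighborhood of it. Its proof is postponed to Section \ref{seccover}.

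\begin{lemma}[Covering lemma]\label{cover}
For a polynomial $g$ on $\R^d$ of degree at most $D$ and $t,\kappa>0$, put $Z(g;t,\kappa):=\{|g|\le t,\ |\nabla g|\ge\kappa\}$.
\begin{enumerate}
\item The set $Z(g;t,\kappa)\cap[-3,3]^d$ has measure $O_D(t/\kappa)$.
\item If the coefficients of $\nabla g$ are $O(1)$ and $t\le1$, then $Z(g;t,\kappa)\cap[-2,2]^d$ meets $O_D(\kappa^{-1}t^{1-d})$ cubes of side $t$.
\item There is $c_0>0$ with the following property. Let $Q=\theta\cdot\nu$ with $|\theta|=1$, and let $0<t_1\le\dots\le t_k\le c_0$. Then
\[
\{\sigma\in[-2,2]^d:|\nabla Q(\sigma)|<t_1\}\subset Z_2\cup\dots\cup Z_k,
\]
where $Z_i$ meets $O(t_i^{-1}t_{i-1}^{1-d})$ cubes of side $t_{i-1}$.
\end{enumerate}
\end{lemma}

\begin{proposition}\label{decay}
There is $c=c(k,q,\omega)>0$ such that, if $(U,\Sigma)$ is $(q,\omega,\eta)$-broad and $1\le|\xi|\le\De^{-1}$, then for every $g:U\to\mathbb C$,
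\[
\E_{\sigma\in\Sigma}\big|\E_{u\in U}\,g(u)e(u\,\xi\cdot\nu(\sigma))\big|^2\lesssim\De^{-2\eta}|\xi|^{-c}\,\E_{u\in U}|g(u)|^2.
\]
\end{proposition}

\begin{proof}
Normalize $\E|g|^2=1$. Put $\rho:=|\xi|$, $Q:=\rho^{-1}\xi\cdot\nu$, and $\Theta(y):=\E_u\,g(u)e(uy)$. We must bound $\E_\sigma|\Theta(\rho Q(\sigma))|^2$. Since $|\Theta|\le1$, we may assume that $\rho$ is large. Choose the scales
\[
t_1:=\rho^{-(q-\omega)/2},\qquad t_i:=t_{i-1}^{(1-\omega)/2}\quad(2\le i\le k).
\]
They satisfy $\De\le t_1\le\dots\le t_k\le c_0$.

By Lemma \ref{cover}(3) and \eqref{frostman}, the proportion of $\sigma\in\Sigma$ with $|\nabla Q(\sigma)|<t_1$ is
\[
\lesssim\De^{-\eta}\sum_{i=2}^kt_i^{-1}t_{i-1}^{1-\omega}\lesssim\De^{-\eta}t_k.
\]
As $t_k$ is a negative power of $\rho$, the contribution of these $\sigma$ is acceptable.

Consider the remaining $\sigma$. Let $m\in\Z$, and apply Lemma \ref{cover}(2) to $Q-m/\rho$ with $t=\rho^{-1}$ and $\kappa=t_1$. By \eqref{frostman}, the proportion of $\sigma\in\Sigma$ with $|\nabla Q(\sigma)|\ge t_1$ and $\rho Q(\sigma)\in[m,m+1]$ is
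\begin{equation}\label{level}
\lesssim\De^{-\eta}t_1^{-1}\rho^{\omega-1}.
\end{equation}
Take a Schwartz function $\phi$ on $\R$ with Fourier support in $[-1,1]$, such that $|\phi|\ge1$ on $Q([-2,2]^d)$ for every choice of $\xi$. The function $\Theta_1(y):=\Theta(y)\phi(y/\rho)$ has Fourier support in $[-3,3]$. Therefore
\[
\sum_{m\in\Z}\sup_{[m,m+1]}|\Theta_1|^2\lesssim\int|\Theta_1|^2
\lesssim\rho\,\E_{u,u'}|g(u)||g(u')|1_{|u-u'|\le2/\rho}
\lesssim\De^{-\eta}\rho^{1-q}.
\]
Multiplying by \eqref{level}, we see that the remaining $\sigma$ contribute $O(\De^{-2\eta}\rho^{-(q-\omega)/2})$.
\end{proof}

\subsection{Proof of Theorem \ref{broad}}

Take a Schwartz function $\phi\ge0$ on $\R^N$ with Fourier support in the unit ball and $\phi\ge1$ on $B(0,A+1)$. Define
\[
f_u(y):=\sum_{v\in V_u}\phi\Big(\frac{y-v}{\De}\Big),\qquad
S:=\E_{\sigma\in\Sigma}\int\big|\E_{u\in U}f_u(y+u\nu(\sigma))\big|^2\,dy.
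\]
Expand the square. All terms are nonnegative, and each tuple satisfying \eqref{relation} gives an integral $\gtrsim\De^N$. Hence $S\gtrsim\De^{\eta}\De^NM$.

On the other hand, Plancherel's theorem gives
\[
S=\int_{|\xi|\le\De^{-1}}\E_\sigma\big|\E_u\widehat{f_u}(\xi)e(u\,\xi\cdot\nu(\sigma))\big|^2\,d\xi.
\]
We have $\|\widehat{f_u}\|_\infty\lesssim\De^NM$ and $\|f_u\|_2^2\lesssim\De^NM$. Put $R:=\De^{-4\eta/c}$. We use the first bound for $|\xi|\le R$, and Proposition \ref{decay} with the second bound for $|\xi|>R$. This gives
\[
\De^\eta\De^NM\lesssim R^N(\De^NM)^2+\De^{2\eta}\De^NM.
\]
For small $\De$ the last term can be absorbed. So $\De^NM\gtrsim\De^\eta R^{-N}$, which proves the theorem.

\section{Proof of Theorem \ref{incidence}}

Suppose that the theorem fails for some $\e>0$. Then there is a sequence of configurations with $\de\to0$ and
\begin{equation}\label{counter}
|E|_\de<\de^\e\lambda^{k+1}\de^{-d}\,\#\cW.
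\end{equation}
After increasing $\lambda$ and discarding points, we may assume that $\#Y(w)=\lambda\de^{-d}$ for all $w$. Put
\[
\Omega:=\{(w,s):w\in\cW,\ s\in Y(w)\}.
\]
Below, $o(1)$ refers to the limit along this sequence, and we pass to subsequences freely.

In Steps 1 and 2 we define the boxes and a function $G(a,b)$ which measures how far they are from being full. Step 3 contains the counting bounds, and Step 4 treats the broad pairs. In Step 5 we integrate over the scales and contradict \eqref{counter}.

\subsection*{Step 1. Boxes and their entropy}

Put $\Gamma:=(\ga,1)$. For $c\in[0,1]^d$, the vectors $\p^\al\Gamma(c)$ with $0\le|\al|\le k$ form a basis of $\R^{n+1}$. Define coordinates $y_\al$ by
\[
w=\sum_{0\le|\al|\le k}y_\al(w,c)\,\p^\al\Gamma(c).
\]
For $w=(x,r)$ we have $y_0=r$, and the other $y_\al$ are the coordinates of $x-r\ga(c)$. For $a,b\in[0,1]$, put
\[
a_\al:=\min(a+|\al|b,1),\qquad B_c(a,b):=\{w:|y_\al(w,c)|\le\de^{a_\al}\text{ for all }\al\}.
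\]
Taylor's theorem gives
\begin{equation}\label{taylor}
\p^\beta\Gamma(c')=\sum_{\al\ge\beta,\ |\al|\le k}\frac{(c'-c)^{\al-\beta}}{(\al-\beta)!}\,\p^\al\Gamma(c)+O(|c'-c|^{k+1-|\beta|}).
\end{equation}
Also, every vector of length $O(\de)$ lies in $O(1)B_c(a,b)$. It follows that
\begin{equation}\label{boxes}
B_{c'}(a,b)\subset O(1)B_c(a,b)\qquad\text{whenever }|c-c'|\lesssim\de^b.
\end{equation}

For a number or vector $z$, let $[z]_a$ be the half-open cube of the $\de^a$-grid containing $z$. For $(w,s)\in\Omega$, let $c$ be the lower corner of $[s]_b$, and define
\[
\cC(a,b):=\Big([s]_b,\ \big([y_\al(w,c)]_{a_\al}\big)_{0\le|\al|\le k}\Big).
\]
A \emph{label} is a finite tuple of functions on $\Omega$ of the forms $w$, $[x]_a$, $[r]_a$, $[s]_b$, $\cC(a,b)$, with parameters independent of $\de$. Its nonempty level sets are its \emph{classes}.

We record two consequences of \eqref{boxes}. First, if $a'\ge a$ and $b'\ge b$, then $\cC(a',b')$ determines $\cC(a,b)$ up to $O(1)$ choices. Second, if the parameters of a label are changed by at most $h$, then the old and new labels determine each other up to $O(\de^{-O(h)})$ choices.

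Call a label \emph{uniform} if the sizes of its classes agree up to a factor $\de^{-o(1)}$. We use a standard pigeonholing lemma.

\begin{lemma}\label{uniform}
Let $m$ partitions of $\Omega$ be given, and put $L:=1+\log_2\#\Omega$. There is $\Omega'\subset\Omega$ with $\#\Omega'\ge\#\Omega/(2L^m)$ such that, for each partition, the sizes of its nonempty intersections with $\Omega'$ agree up to a factor $4mL^m$.
\end{lemma}

\begin{proof}
Choose dyadic numbers $n_1,\dots,n_m$ and a subset of size at least $\#\Omega/L^m$, such that for every $i$ each point of the subset lies in a class of the $i$-th partition of size in $[n_i,2n_i)$. The subset meets at most $\#\Omega/n_i$ classes of the $i$-th partition. Whenever such a class has fewer than $n_i/(2mL^m)$ remaining points, delete them. Repeat until no further deletion is possible. At most $\#\Omega/(2L^m)$ points are deleted in total.
\end{proof}

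Enumerate the labels with rational parameters, and apply the lemma to the first $m$ of them, where $m\to\infty$ slowly as $\de\to0$. Replace $\Omega$ by the resulting subset, which has relative size $\de^{o(1)}$. Every rational label is now uniform. Along a subsequence, the limit
\[
H(X):=\lim\frac{\log(\text{number of classes of }X)}{\log(1/\de)}
\]
exists for all rational labels $X$. By the second consequence of \eqref{boxes}, it exists for all labels and is Lipschitz in their parameters. Put $H(X\,|\,X'):=H(X,X')-H(X')$.

A subset of $\Omega$ of relative size $\de^{o(1)}$ meets a $\de^{o(1)}$ fraction of the classes of any uniform label. So passing to such a subset does not change $H$ on rational labels, and by continuity it does not change $H$ at all. By Lemma \ref{uniform}, we may therefore assume at any time that finitely many given labels are uniform.

This has two consequences. First, $H$ is a limit of normalized Shannon entropies, so additional conditioning does not increase $H(X\,|\,X')$. Second, when $X'$ and $(X,X')$ are uniform,
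\begin{equation}\label{count}
X\text{ takes }\de^{-H(X|X')+o(1)}\text{ values on every class of }X'.
\end{equation}

\subsection*{Step 2. The function $G$}

Define
\[
D(b):=db-H([s]_b\,|\,w),\qquad\omega(b):=D'(b).
\]
The function $D$ is Lipschitz and nondecreasing, and $D(0)=0$. The set $\Omega$ still has $\de^{o(1)}\lambda\de^{-d}\#\cW$ points, with at most $\lambda\de^{-d}$ for each $w$. Hence
\begin{equation}\label{exponents}
\#\cW=\de^{-H(w)+o(1)},\qquad\lambda=\de^{D(1)+o(1)}.
\end{equation}
Define Lipschitz functions on $[0,1]^2$ by
\[
T(a,b):=db+\sum_{1\le|\al|\le k}\min(a+|\al|b,1),\qquad G(a,b):=T(a,b)-H(\cC(a,b)).
\]
The sum has $n$ terms. Put $G_0:=n-H(w)$.

The label $\cC(a,0)$ determines $[x]_a$ up to $O(1)$ choices. Since the $x$-coordinates are $\de$-separated, $H([x]_a)\ge H(w)-n(1-a)$. Also, $\cC(1,b)$ and $(w,[s]_b)$ determine each other up to $O(1)$ choices. Therefore
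\begin{equation}\label{boundary}
G(a,0)\le G_0,\qquad G(1,b)=G_0+D(b).
\end{equation}
The $\de$-cube containing $(s,x-r\ga(s))$ determines $\cC(0,1)$ up to $O(1)$ choices, so
\[
|E|_\de\ge\de^{-d-n+G(0,1)+o(1)}.
\]
In view of \eqref{exponents}, we contradict \eqref{counter} once we prove
\begin{equation}\label{goal}
G(0,1)\le G_0+(k+1)D(1).
\end{equation}

For small $h>0$, put
\[
P_h(a,b):=H\big([r]_{a+h}\,|\,\cC(a,b)\big),\qquad S_h(a,b):=H\big([s]_{b+h}\,|\,\cC(a,b)\big).
\]
Then $0\le P_h\le h$, and $P_h$ is nonincreasing in $b$. Similarly $0\le S_h\le dh$, and $S_h$ is nonincreasing in $a$. Since $\cC(a,b)$ is a function of $(w,[s]_b)$,
\begin{equation}\label{Slower}
S_h(a,b)\ge dh-\big(D(b+h)-D(b)\big).
\end{equation}
Finally, for $a<1$ define the local dimension of the radii by
\[
q(a,b):=\liminf_{h\to0^+}\frac{P_h(a,b)}{h}\in[0,1].
\]
This is a Borel function, and it is nonincreasing in $b$.

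\subsection*{Step 3. Counting bounds}

\begin{lemma}\label{counting}
For almost every $(a,b)\in(0,1)^2$,
\[
\p_aG+q\ge0,\qquad\p_bG\le k(\p_aG+q)+\omega.
\]
\end{lemma}

\begin{proof}
Assume that $G$ is differentiable at $(a,b)$ and that $D$ is differentiable at $b$.

To determine $\cC(a+h,b)$ from $\cC(a,b)$, we specify $[r]_{a+h}$ and then refine each $y_\al$ with $\al\ne0$. Hence
\[
H(\cC(a+h,b))\le H(\cC(a,b))+P_h(a,b)+T(a+h,b)-T(a,b).
\]
That is, $G(a+h,b)-G(a,b)\ge-P_h(a,b)$. Divide by $h$, and let $h\to0$ along a sequence which attains the lower limit defining $q$. This gives the first inequality.

For the second inequality, consider the label $X:=(\cC(a+kh,b),[s]_{b+h})$. By \eqref{Slower},
\[
H(X)\ge H(\cC(a+kh,b))+dh-\big(D(b+h)-D(b)\big).
\]
Let $c'$ be the lower corner of $[s]_{b+h}$. By \eqref{boxes}, $X$ is determined up to $O(1)$ choices by $[s]_{b+h}$, by $[r]_{a+kh}$, and by the coordinates $y_\al(w,c')$, $\al\ne0$, at resolution $\de^{\min(a+kh+|\al|b,1)}$. Since $|\al|\le k$, these resolutions are at least as fine as those in $\cC(a,b+h)$. Counting the refinements gives
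\[
H(X)\le H(\cC(a,b+h))+P_{kh}(a,b+h)+T(a+kh,b)-T(a,b+h)+dh.
\]
We compare the two bounds and use $P_{kh}(a,b+h)\le P_{kh}(a,b)$. The result is
\[
G(a,b+h)-G(a+kh,b)\le P_{kh}(a,b)+D(b+h)-D(b).
\]
Divide by $h$, and let $h\to0$ along a sequence with $P_{kh}(a,b)/(kh)\to q(a,b)$.
\end{proof}

\subsection*{Step 4. Broad pairs of scales}

\begin{proposition}\label{broadscale}
For almost every $(a,b)\in(0,1)^2$ with $q(a,b)>\omega(b)$, we have $\p_aG+q=0$.
\end{proposition}

\begin{proof}
For $a,b\le1-h$, define
\[
I_h(a,b):=\big(P_h(a,b)-P_h(a,b+h)\big)+\big(S_h(a,b)-S_h(a+h,b)\big).
\]
Both terms are nonnegative. The integral of the first in $b$ is at most $h^2$, and the integral of the second in $a$ is at most $dh^2$. So the sum of $I_h/h$ over dyadic $h$ is integrable on the square. Consequently, for almost every $(a,b)$,
\begin{equation}\label{independence}
I_h(a,b)=o(h)\qquad\text{as }h\to0\text{ through dyadic values}.
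\end{equation}

Fix such a point at which $G$ and $D$ are differentiable, Lemma \ref{counting} holds, and $q:=q(a,b)>\omega:=\omega(b)$. Let $j\le k$ be the largest integer with $a+jb<1$. Let $N$ be the number of $\al$ with $1\le|\al|\le j$. Fix $\eta>0$. We claim that for all sufficiently small dyadic $h$,
\begin{equation}\label{claim}
H\big(\cC(a+h,b)\,|\,\cC(a,b)\big)\ge P_h(a,b)+(N-C\eta)h,
\end{equation}
where $C$ does not depend on $\eta$ or $h$.

Let us first see that the claim suffices. For small $h$ we have $T(a+h,b)-T(a,b)=Nh$. So \eqref{claim} gives $G(a+h,b)-G(a,b)\le-P_h(a,b)+C\eta h$, and hence $\p_aG\le-q+C\eta$. We let $\eta\to0$ and use Lemma \ref{counting}.

If $j=0$, then $\cC(a+h,b)$ refines only the coordinate $r$, and \eqref{claim} is an equality with $C=0$. Assume that $j\ge1$. By \eqref{independence}, \eqref{Slower} and the definition of $q$, every sufficiently small dyadic $h$ satisfies
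\begin{equation}\label{smallh}
h\le\min(b,1-b),\qquad a+h+jb\le1,\qquad I_h(a,b)\le\eta h/2,
\end{equation}
and, for all $0\le h'\le h$,
\begin{equation}\label{rates}
P_{h'}(a,b)\ge qh'-\eta h/2,\qquad S_{h'}(a,b)\ge(d-\omega)h'-\eta h/2.
\end{equation}
Fix such an $h$ and put $\De:=\de^h$. We may assume that the finitely many labels used below are uniform.

\medskip
\noindent\emph{Rescaling a box.}
Fix a class $\Omega_0$ of $\cC(a,b)$. Let $c$ be the corner of its cube $[s]_b$, and let $w_0=(x_0,r_0)$ come from one of its points. For $(w,s)\in\Omega_0$, consider
\begin{equation}\label{rescale}
u=\frac{r-r_0}{\de^a},\qquad\sigma=\frac{s-c}{\de^b},\qquad
v=\Big(\frac{y_\al(w,c)-y_\al(w_0,c)}{\de^{a+|\al|b}}\Big)_{1\le|\al|\le j}.
\end{equation}
In these formulas we round $r$, $s$ and $y_\al(w,c)$ down to the grids of side $\de^{a+h}$, $\de^{b+h}$ and $\de^{a+h+|\al|b}$. This changes $u,\sigma,v$ by $O(\De)$.

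Let $U$, $\Sigma$ and $V$ be the sets of values of $u$, $\sigma$ and $(u,v)$. They are $\De$-separated, and they correspond bijectively to the values of $[r]_{a+h}$, $[s]_{b+h}$ and $\cC(a+h,b)$ on $\Omega_0$. Put $V_u:=\{v:(u,v)\in V\}$ and $M:=\max_u\#V_u$. By \eqref{count},
\begin{equation}\label{sizes}
\begin{gathered}
\#U=\de^{-P_h(a,b)+o(1)},\qquad\#\Sigma=\de^{-S_h(a,b)+o(1)},\\
\#V=\de^{-H(\cC(a+h,b)|\cC(a,b))+o(1)},\qquad M=\de^{o(1)}\#V/\#U.
\end{gathered}
\end{equation}
Again by \eqref{count}, an interval of length $\de^{h'}$ contains at most a fraction $\de^{P_{h'}(a,b)-o(1)}$ of $U$. A cube of side $\de^{h'}$ contains at most a fraction $\de^{S_{h'}(a,b)-o(1)}$ of $\Sigma$. We use this for $h'$ in a finite grid of spacing at most $\eta h/(4d)$. By \eqref{rates}, the pair $(U,\Sigma)$ is $(q,\omega,\eta)$-broad for small $\de$.

\medskip
\noindent\emph{Counting tuples.}
The triple $(\sigma,u,v)$ takes $\de^{-S_h(a+h,b)+o(1)}\#V$ values on $\Omega_0$. For each value, choose a point $(w,s)\in\Omega_0$ which attains it. Consider the points $(w',s')\in\Omega_0$ having the same label $\cC(a,b+h)$ as $(w,s)$, and let $u',v'$ be their rescaled coordinates. By \eqref{count}, they give $\de^{-P_h(a,b+h)+o(1)}$ different values of $u'$.

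Let us check that each such point satisfies \eqref{relation}. By \eqref{boxes}, $w'-w\in O(1)B_s(a,b+h)$. Removing the coordinate $\al=0$, we get
\[
w'-w-(r'-r)\Gamma(s)\in O(1)B_s(a+h,b)\subset O(1)B_c(a+h,b).
\]
By \eqref{taylor} with $\beta=0$, it follows that for $1\le|\al|\le j$,
\[
y_\al(w'-w,c)=(r'-r)\frac{(s-c)^\al}{\al!}+O(\de^{a+(k+1)b})+O(\de^{a+h+|\al|b}).
\]
Divide by $\de^{a+|\al|b}$ and use $h\le b$. This gives \eqref{relation} with $A=O(1)$.

By \eqref{sizes} and \eqref{smallh}, the number of tuples satisfying \eqref{relation} is at least
\[
\de^{I_h(a,b)+o(1)}\,\#\Sigma\,(\#U)^2M\ge\De^\eta\,\#\Sigma\,(\#U)^2M.
\]
Theorem \ref{broad} gives $M\ge\De^{-N+C\eta}$. By \eqref{sizes}, this is \eqref{claim}.
\end{proof}

\subsection*{Step 5. Integrating over the scales}

Fix $\kappa>0$, and put $\tilde q:=q+\kappa$ and $\tilde\omega:=\omega+\kappa$. We claim that almost everywhere
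\begin{equation}\label{transport}
\tilde q\,(\p_bG-\omega)\le k\tilde\omega\,(\p_aG+\tilde q).
\end{equation}
The right hand side is nonnegative by Lemma \ref{counting}. At a broad pair, Proposition \ref{broadscale} and Lemma \ref{counting} give $\p_bG\le\omega$, so the left hand side is nonpositive. At a narrow pair we have $\tilde q\le\tilde\omega$, and \eqref{transport} follows from $\p_bG-\omega\le k(\p_aG+\tilde q)$.

Consider the Lipschitz function
\[
F(a,b):=\max\big(G(a,b)-G_0-(k+1)D(b)-k\kappa b,\ 0\big).
\]
By \eqref{boundary}, $F(a,0)=F(1,b)=0$. The gradient of $F$ vanishes almost everywhere on $\{F=0\}$. So \eqref{transport} gives
\begin{equation}\label{transportF}
\tilde q(a,b)\,\p_bF\le k\tilde\omega(b)\,\p_aF\qquad\text{almost everywhere}.
\end{equation}
We integrate this over $[0,1]^2$. The right hand side gives
\[
-k\int_0^1\tilde\omega(b)F(0,b)\,db\le0.
\]
For the left hand side, fix $a<1$. Since $\tilde q$ is nonincreasing in $b$, the set $\{b:\tilde q(a,b)>t\}$ is an interval with endpoints $0$ and some $\beta(t)$. Here $\beta(t)=0$ if the set is empty, and $\beta(t)=1$ for $t<\kappa$. Since $F(a,0)=0$ and $F\ge0$,
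\[
\int_0^1\tilde q(a,b)\,\p_bF(a,b)\,db=\int_0^{1+\kappa}F(a,\beta(t))\,dt\ge\kappa F(a,1).
\]
Thus $\int_0^1F(a,1)\,da\le0$. By continuity, $F(0,1)=0$. Letting $\kappa\to0$ gives \eqref{goal}. Theorem \ref{incidence} is proved.

\section{Proof of Theorem \ref{main}}

\subsection{Reduction to one frequency scale}

We first reduce to complete maps. Fix $s_0$ in the support of $\psi$. The matrix with columns $\p^\al\ga(s_0)$, $1\le|\al|\le k$, has linearly independent rows. Add rows to make it invertible, and let $\ga_1$ be a polynomial map whose derivatives at $s_0$ are given by the new rows. Then $\tilde\ga:=(\ga,\ga_1)$ is $k$-complete near $s_0$.

An $L^p$ bound for $M_{\tilde\ga}$ implies the same bound for $M_\ga$. To see this, restrict to $r\le R$, apply the bound to $|f|\otimes1_{B(0,L)}$, and let $L\to\infty$ and then $R\to\infty$. By positivity, a finite covering and an affine change of the variable $s$, we may now assume that $\ga$ is $k$-complete on $[0,1]^d$ and that $\psi\in C_c^\infty((0,1)^d)$.

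Let $\Pi_\de$ be a smooth Littlewood--Paley projection to $|\xi|\sim\de^{-1}$.

\begin{proposition}\label{onescale}
For $k\le p\le k+1$, $0<\de<1$ and $\e>0$,
\[
\Big\|\sup_{1\le r\le2}|A_r\Pi_\de f|\Big\|_p\lesssim_\e\de^{\frac1k-\frac1p-\e}\|f\|_p.
\]
\end{proposition}

Let us assume the proposition and finish the proof. By interpolation with the trivial $L^\infty$ bound, for every $k<p<\infty$ the norm above is $O(\de^c)$ for some $c=c(p)>0$. For $2^m\le r\le2^{m+1}$, the frequencies $|\xi|\lesssim2^{-m}$ contribute at most a constant times the Hardy--Littlewood maximal function of $f$. For $i\ge1$, rescaling gives
\[
\Big\|\sup_{m\in\Z}\sup_{2^m\le r\le2^{m+1}}|A_r\Pi_{2^{m-i}}f|\Big\|_p^p
\lesssim2^{-cip}\sum_m\|\widetilde\Pi_{2^{m-i}}f\|_p^p\lesssim2^{-cip}\|f\|_p^p.
\]
Here $\widetilde\Pi$ is a slightly wider projection, and the last step uses $p\ge2$. Summing the norms in $i$ proves Theorem \ref{main}.

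\subsection{A positive maximal operator}

For a function $F$ on $[0,1]^d\times\R^n$, define
\[
\cN F(x):=\sup_{1\le r\le2}\int_{[0,1]^d}|F(s,x-r\ga(s))|\,ds.
\]

\beg{}in{lemma}\label{nikodym}
Suppose that each $F(s,\cdot)$ has Fourier support in $\{|\xi|\lesssim\de^{-1}\}$. Then for every $\e>0$,
\[
\|\cN F\|_{k+1}\lesssim_\e\de^{-\e}\|F\|_{k+1},\qquad
\|\cN F\|_k\lesssim_\e\de^{-\frac1{k^2}-\e}\|F\|_k.
\]
\end{lemma}

\begin{proof}
In the setting of Theorem \ref{incidence}, a $\de$-cube of $\R^{d+n}$ comes from $O(\de^{-1})$ pairs $(w,s)$, because $x$ must lie within $O(\de)$ of a bounded segment. Hence $|E|_\de\gtrsim\de\lambda\de^{-d}\#\cW$. We use this when $\lambda\le\de^{1/k}$, and \eqref{incidenceineq} when $\lambda>\de^{1/k}$. In both cases,
\begin{equation}\label{incidencek}
|E|_\de\gtrsim_\e\de^{\frac1k+\e}\lambda^k\de^{-d}\,\#\cW.
\end{equation}

The integral defining $\cN$ is an average of Riemann sums over the sets $S=(\theta+\de\Z^d)\cap[0,1]^d$. By the inequalities of Minkowski and H\"older, it suffices to prove the lemma uniformly in $S$, with $ds$ replaced on both sides by $\de^d$ times the counting measure on $S$.

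By the Fourier support assumption, replacing $|F(s,\cdot)|$ by its supremum on each $\de$-cube increases its $L^p$ norm by a bounded factor. So we consider nonnegative $F(s,\cdot)$ which are constant on $\de$-cubes. Since the operator is local, we may restrict $x$ to $[0,1]^n$ and $F$ to a bounded set. Values of $F$ below $\de^{d+n}\max F$ are harmless. At the cost of $O(\log\de^{-1})$, we may thus assume that $F$ is an indicator function.

The nonzero values of $\cN F$ now lie between $\de^d$ and $O(1)$. For dyadic $\lambda$ in this range, choose a maximal $\de$-separated subset of $\{\cN F\ge\lambda\}$. For each of its points $x$, choose a radius $r$ attaining the supremum, and put
\[
Y(x,r):=\{s\in S:F(s,x-r\ga(s))=1\}.
\]
For the resulting configuration, $|\{\cN F\ge\lambda\}|\lesssim\de^n\#\cW$ and $\de^{d+n}|E|_\de\lesssim\|F\|_1$. By \eqref{incidenceineq} and \eqref{incidencek},
\[
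\lambda^{k+1}|\{\cN F\ge\lambda\}|\lesssim_\e\de^{-\e}\|F\|_1,\qquad
\lambda^k|\{\cN F\ge\lambda\}|\lesssim_\e\de^{-\frac1k-\e}\|F\|_1.
\]
It remains to sum over the $O(\log\de^{-1})$ values of $\lambda$.
\end{proof}

\subsection{Proof of Proposition \ref{onescale}}

We may assume that $\e$ and $\de$ are small. For a fixed frequency, only a small set of parameters $s$ is stationary. We use a decomposition in the spirit of \cite{PS07} to turn this fact into a gain in $\|F\|_p$.

For $|\xi|\sim\de^{-1}$, write $\Phi(s):=\xi\cdot\ga(s)$. Take $\chi\in C_c^\infty((-2,2))$ with $\chi=1$ on $[-1,1]$. For dyadic $\ell$, put
\[
\chi_\ell(s,\xi):=\prod_{2\le|\al|\le k}\chi\big(\ell^{|\al|}\p^\al\Phi(s)\big).
\]
Choose dyadic numbers $\ell_0\le\ell_1$ with $\ell_0\sim\de^{1/2}$, $\ell_1\sim\de^{1/k}$ and $\chi_{\ell_0}=1$ for $|\xi|\sim\de^{-1}$. Put $\zeta_\ell:=\chi_\ell-\chi_{2\ell}$ for $\ell_0\le\ell<\ell_1$, and $\zeta_{\ell_1}:=\chi_{\ell_1}$. These $O(\log\de^{-1})$ functions add up to $1$. Define
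\[
b_\ell(s,\xi):=\zeta_\ell(s,\xi)\prod_{i=1}^d\chi\big(\de^\e\ell\,\p_i\Phi(s)\big).
\]
For fixed $s$, each factor $\chi(\cdots)$ is $\chi$ composed with a linear function of $\xi$. It is therefore the Fourier transform of a measure of mass $O(1)$. So $\zeta_\ell(s,\cdot)$ and $b_\ell(s,\cdot)$ are multipliers on $L^\infty$ with norm $O(1)$.

\subsubsection*{The nonstationary part}
On the support of $\chi_\ell$ or $\chi_{2\ell}$ we have $|\p^\al\Phi|\lesssim_\al\ell^{-|\al|}$ for all $|\al|\ge2$. For $|\al|>k$ this is because $\de^{-1}\lesssim\ell^{-k}$. It follows that $|\p_s^\beta(\zeta_\ell-b_\ell)|\lesssim_\beta\ell^{-|\beta|}$. On the support of $\zeta_\ell-b_\ell$ we also have $|\nabla\Phi|\ge\de^{-\e}\ell^{-1}$.

Each integration by parts therefore gains $\de^\e$. The multiplier
\[
\int e(-r\Phi(s))(\zeta_\ell-b_\ell)(s,\xi)\psi(s)\,ds
\]
and its derivative in $r$ are $O_{\e,L}(\de^L)$ for every $L$, uniformly for $1\le r\le2$. By Plancherel's theorem and the fundamental theorem of calculus in $r$, the corresponding maximal operator has norm $O_{\e,L}(\de^L)$ on $L^2$. It has norm $O(1)$ on $L^\infty$. By interpolation, it is negligible for $k\le p\le k+1$.

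\subsubsection*{The stationary part}
Let $F_\ell(s,\cdot)$ be obtained by applying the multiplier $b_\ell(s,\cdot)$ to $\Pi_\de f$. What remains of $A_r\Pi_\de f(x)$ is
\begin{equation}\label{stationary}
\sum_\ell\int F_\ell(s,x-r\ga(s))\psi(s)\,ds=O\Big(\sum_\ell\cN F_\ell(x)\Big).
\end{equation}
We claim that for each $|\xi|\sim\de^{-1}$,
\begin{equation}\label{support}
|\{s\in[0,1]^d:b_\ell(s,\xi)\ne0\}|\lesssim_\e\de^{-(d+1)\e}\ell\lesssim\de^{\frac1k-(d+1)\e}.
\end{equation}

At each point of this set, $|\p^\al\Phi|\gtrsim\ell^{-|\al|}$ for some $2\le|\al|\le k$. For $\ell<\ell_1$ this holds because otherwise $\chi_\ell=\chi_{2\ell}=1$. For $\ell=\ell_1$, completeness gives $|\p^\al\Phi|\gtrsim\de^{-1}$ for some $1\le|\al|\le k$, and $|\al|=1$ is excluded by $|\nabla\Phi|\lesssim\de^{-\e-1/k}$.

Write $\p^\al=\p_i\p^\beta$. Since $|\beta|\ge1$, the function $g:=\ell^{|\al|}\p^\beta\Phi$ satisfies $|g|\lesssim\de^{-\e}\ell$ and $|\nabla g|\gtrsim1$ at that point. On each of the $O(\de^{-d\e})$ cubes of side $\de^\e$, the function $g$ agrees with a Taylor polynomial of degree $O(1/\e)$ up to an error $O_\e(\de)$ in $C^1$. Applying Lemma \ref{cover}(1) to these polynomials proves \eqref{support}.

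By \eqref{support} and Plancherel's theorem, $\|F_\ell\|_2^2\lesssim_\e\de^{1/k-O(\e)}\|f\|_2^2$. Also $\|F_\ell\|_\infty\lesssim\|f\|_\infty$. Hence
\[
\|F_\ell\|_p\lesssim_\e\de^{\frac1{kp}-O(\e)}\|f\|_p\qquad\text{for }p\ge2.
\]
We combine this with \eqref{stationary} and Lemma \ref{nikodym}. The resulting operator norm is $O_\e(\de^{-O(\e)})$ for $p=k$, and $O_\e(\de^{\frac1{k(k+1)}-O(\e)})$ for $p=k+1$. These are the two endpoints of Proposition \ref{onescale}. The other exponents follow by interpolation.

\section{A covering lemma for sublevel sets}\label{seccover}

It remains to prove Lemma \ref{cover}. Part (3) is a simple version of the covering of sublevel sets in \cite[Section 4]{GGO23}, which builds on \cite[Lemma 2.14]{GZK20}. We only need to count cubes, so there is no need to parametrize the graphs.

\begin{proof}[Proof of Lemma \ref{cover}]
(1) At each point of $Z(g;t,\kappa)$ we have $|\p_ig|\ge\kappa/\sqrt d$ for some $i$. On a line parallel to the $i$-th axis, the set where $|g|\le t$ and $|\p_ig|\ge\kappa/\sqrt d$ is a union of $O_D(1)$ intervals. The function $g$ is monotone on each of them, so each has length $O(t/\kappa)$. Now integrate in the other variables.

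(2) If $t\gtrsim\kappa$, the bound follows by counting all cubes. If $t$ is a sufficiently small multiple of $\kappa$, then every cube of side $t$ meeting $Z(g;t,\kappa)\cap[-2,2]^d$ is contained in $Z(g;O(t),\kappa/2)\cap[-3,3]^d$. We apply (1) and divide by $t^d$.

(3) The polynomial $Q$ is nonconstant and has degree at most $k$. By compactness, there is $c_0\in(0,1)$ such that $\max_{1\le|\al|\le k}|\p^\al Q|\ge c_0$ on $[-2,2]^d$ for all unit vectors $\theta$.

Suppose that $|\nabla Q(\sigma)|<t_1$. Let $i\ge1$ be the smallest integer with $\max_{|\al|=i}|\p^\al Q(\sigma)|\ge t_i$. Then $2\le i\le k$, and by minimality $\sigma$ belongs to
\[
Z_i:=[-2,2]^d\cap\bigcup_{|\beta|=i-1}Z(\p^\beta Q;t_{i-1},t_i).
\]
The required bound for $Z_i$ follows from (2).
\end{proof}

\end{document}
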